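# The theory of the hyperfinite II₁ factor has unbounded quantifier complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Farah, Goldbring, Hart and Sherman proved that the theory of the hyperfinite II₁ factor $R$ is not model complete. We prove that its quantifier hierarchy is strict at every level, that it has no axiomatization of bounded quantifier complexity, and that it is Turing equivalent to true arithmetic. We characterize the definable predicates of $R$ and deduce that $R$ is the only separable existentially closed model of its theory. We also show that existentially closed II₁ factors have continuum many theories. The main tool is a single formula that defines every finite set of matrix tuples.

## 1. Introduction

We work in continuous logic for tracial von Neumann algebras [FHS]. Let $\mathcal L_0$ be the set of quantifier-free formulas. Let $\mathcal L_{k+1}$ consist of the continuous combinations of formulas $\inf_y\varphi$ and $\sup_y\varphi$, where $\varphi\in\mathcal L_k$ and $y$ is a finite, possibly empty, tuple. Thus $\mathcal L_k$ contains all prenex formulas with at most $k$ quantifier blocks.

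An embedding is *$k$-elementary* if it preserves the values of all formulas in $\mathcal L_k$. We write $M\equiv_kN$ if $M$ and $N$ agree on the sentences in $\mathcal L_k$. "Embeddable" means embeddable in an ultrapower of $R$, and "e.c." means existentially closed.

### Previous results

- Goldbring, Hart and Sinclair [GHS] showed that $\mathrm{Th}(R)$ does not eliminate quantifiers. Farah, Goldbring, Hart and Sherman [FGHS] showed that it is not model complete. Equivalently, some embedding between its models is not 1-elementary. Farah, Jekel and Pi [FJP] extended this to every II₁ factor $M$ such that $\mathbb M_2(M)$ embeds in an ultrapower of $M$. These results concern only the first level of the hierarchy.
- It is shown in [FGHS] that $\mathrm{Th}(R)$ is not $\exists\forall$-axiomatizable. Question 2.5 there asks whether it is $\forall\exists$-axiomatizable.
- Goldbring and Hart showed that $\mathrm{Th}(R)$ is hyperarithmetical [GH2]. Using $\mathrm{MIP}^*=\mathrm{RE}$, they showed that its universal part is not computable [GH4].
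- $R$ is an e.c. embeddable factor [FGHS, Lemma 2.1]. Whether all e.c. embeddable factors are elementarily equivalent, and whether $R$ is infinitely generic among them, are open questions in [GH1] and [GH3, Questions 5.9 and 6.5].

### New results

**Theorem A.** Let $k\ge0$.

1. There are separable models $M\subseteq N$ of $\mathrm{Th}(R)$ whose inclusion is $k$-elementary but not $(k+1)$-elementary.
2. There are $2^{\aleph_0}$ pairwise non-elementarily equivalent separable II₁ factors $M$ with $M\equiv_kR$. Hence $\mathrm{Th}(R)$ cannot be axiomatized by sentences in $\mathcal L_k$.

The main theorem of [FGHS] is the case $k=0$ of (1). Part (2) answers their Question 2.5. Together with [FGHS, Corollary 2.4], it shows that no embeddable II₁ factor has an $\forall\exists$-axiomatizable theory.

**Theorem B.** From a sentence $\rho$ of first-order arithmetic one can compute a sentence whose value in $R$ is $0$ if $\rho$ is true and $1$ if $\rho$ is false. The theory of $R$ is Turing equivalent to true arithmetic.

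Write $R$ as the closure of $\bigcup_n\mathbb M_{2^n}$. Let $\Omega$ be the computable set of contractions in this union with entries in $\mathbb Q(i)$. It is dense in the unit ball $(R)_1$. Call $f:(R)_1^m\to\mathbb R$ *arithmetical* if $\{(a,r)\in\Omega^m\times\mathbb Q:f(a)<r\}$ is an arithmetical set. A *definable predicate* is a uniform limit of formulas without parameters.

**Theorem C.** A function on $(R)_1^m$ is a definable predicate if and only if it is a uniform limit of functions that are Lipschitz, arithmetical, and invariant under simultaneous unitary conjugation.

**Theorem D.** Every separable e.c. model of $\mathrm{Th}(R)$ is isomorphic to $R$. Consequently, e.c. embeddable factors are not all elementarily equivalent, and $R$ is not infinitely generic.

This answers the two questions from [GH1, GH3]. It also refutes Proposition 5.21 and Corollaries 5.22–5.23 of [FGHS], and Corollary 5.24 for separable models. The proof of that proposition treats an arbitrary embedding into $R^{\mathcal U}$ as elementary.

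**Theorem E.** There is a II₁ factor, e.c. among all tracial von Neumann algebras, whose theory computes true second-order arithmetic. There are $2^{\aleph_0}$ pairwise non-elementarily equivalent separable e.c. II₁ factors.

We do not settle whether every II₁ factor fails to be model complete. For embeddable e.c. factors we obtain only two distinct theories.

### Sources of the method

Spectral gap is used for definability in [G, FJP], and recently for matrix ultraproducts in [AT2, AG]. Ando and Goldbring [AG] define groups there by the test $WvW^*=v\otimes v$ and quantify over them using linear penalties. We use both devices.

Our main additional step is to realize an arbitrary finite set as the image of such a group under one fixed polynomial. Hyperfiniteness then lets us quantify over exactly the finite sets. The applications are modelled on the classical study of e.c. structures through arithmetic [HW]. We do not use $\mathrm{MIP}^*=\mathrm{RE}$.

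## 2. Conventions and quoted facts

Embeddings are unital and trace preserving. A *matrix subfactor* is a unital copy of some $\mathbb M_n$. Any two embeddings of $\mathbb M_n$ in a finite factor are unitarily conjugate. Every contraction in a tracial von Neumann algebra is an average of two unitaries.

After rescaling, all variables and parameters range over the unit ball. For tuples put $d(x,y)=\max_i\|x_i-y_i\|_2$.

A *basic formula* is built from $\operatorname{Re}\tau(P)$ and $\|P\|_2$, for $*$-polynomials $P$ over $\mathbb Q(i)$, using rational affine combinations, $\max$, $\min$, $\sup$ and $\inf$. A basic formula has a computable Lipschitz constant. By Stone–Weierstrass, every formula in $\mathcal L_k$ is a uniform limit of basic formulas in $\mathcal L_k$.

As an oracle, $\mathrm{Th}(M)$ is the set of pairs $(\sigma,r)$ with $\sigma$ a basic sentence, $r\in\mathbb Q$ and $\sigma^M<r$. In $R$, quantifiers may be restricted to $\Omega$, and each block costs one Turing jump. This gives:

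**(F0)** The values in $R$ of basic $\mathcal L_k$-formulas at tuples from $\Omega$ can be computed to any precision from $\emptyset^{(k)}$, uniformly in all the data.

We fix integers $h,\kappa$ for which both (F1) and (F2) hold.

**(F1) Quantum expanders** ([Ha]; see [AT2, Lemma 3.1] for explicit ones). For every $n$ there are $u_1,\dots,u_h\in U(n)$ with $\|x-\operatorname{tr}(x)\|_2^2\le\kappa^2\sum_i\|[u_i,x]\|_2^2$ for all $x\in\mathbb M_n$. Here $\operatorname{tr}$ is the normalized trace.

**(F2) Property (T)** [BHV]. The group $\Gamma=SL_3(\mathbb Z)$ has generators $g_1,\dots,g_h$ such that, in every unitary representation $\pi$, each vector $\xi$ is within $\kappa\sum_i\|\pi(g_i)\xi-\xi\|$ of the invariant vectors.

**(F3) Completeness** ([BP], applied to the recursive axioms in [FHS]). The basic sentences that are positive in every tracial von Neumann algebra form a recursively enumerable set.

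**(F4) Robinson's test** (see [FGHS, §1.1] and [FJP, §2.4]). If every embedding between models of a continuous theory is existential, then every formula is, modulo that theory, a uniform limit of existential formulas.

## 3. One formula for all finite sets

For $u=(u_1,\dots,u_h)$ define the nonnegative formulas
$$
\begin{aligned}
\beta(y;u)&=\sup_z\Big(\|[y,z]\|_2-2\kappa\sum_i\|[u_i,z]\|_2\Big),\\
\gamma(y;W,S)&=\|WyW^*-ySyS^*\|_2+4\|1-y^*y\|_2,\\
\zeta(y;u,W,S)&=12\beta(y;u)+\gamma(y;W,S).
\end{aligned}
$$
Define a $*$-polynomial $Q(y;V,A,b)$ by
$$
s=VyV^*,\qquad w=sAs^*,\qquad c=wbw^*,\qquad Q=cb^*+b^*c. \tag{1}
$$
Fix $m\ge1$. For $q=(V,A_1,\dots,A_{2m},b)$, let $P(y;q)$ be the $m$-tuple with entries
$$
P_i(y;q)=\tfrac12\big(Q(y;V,A_i,b)+Q(y;V,A_{m+i},b)\big).
$$
On contractions, $P$ is 8-Lipschitz in $y$. For $p=(u,W,S,q)$ put
$$
\psi_m(x;p)=\inf_y\big(d(x,P(y;q))+8\zeta(y;u,W,S)\big).
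$$
This is a basic formula in $\mathcal L_2$, and it is 1-Lipschitz in $x$.

**Lemma 3.1.** Let $B\subseteq M$ be tracial von Neumann algebras, let $\emptyset\ne G\subseteq U(B)$, and let $W,S\in U(M)$. Suppose that:

(i) $\beta(y;u)=0$ for $y\in(B)_1$, and $\beta(y;u)\ge\|y-E_By\|_2$ for $y\in(M)_1$;

(ii) $\|WvW^*-vSvS^*\|_2\ge\operatorname{dist}(v,G)$ for $v\in U(B)$, and the left side vanishes on $G$.

Then $\psi_m(x;p)=\operatorname{dist}(x,P(G;q))$ for all $x$ and $q$.

*Proof.* Clearly $\zeta$ vanishes on $G$. Since $P$ is 8-Lipschitz, it suffices to prove $\zeta(y)\ge\operatorname{dist}(y,G)$.

Write $a=E_By=v|a|$ with $v\in U(B)$. Then $\|a-v\|_2\le\|1-a^*a\|_2$. The first term of $\gamma$ is 3-Lipschitz, so (ii) gives $\operatorname{dist}(a,G)\le\gamma(a)$. As $\gamma$ is 11-Lipschitz,
$$
\operatorname{dist}(y,G)\le\|y-a\|_2+\gamma(a)\le12\|y-a\|_2+\gamma(y)\le\zeta(y).\qquad\square
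$$

If $B$ is a matrix subfactor of a II₁ factor $M$, then $M=B\otimes(B'\cap M)$ and $(B'\cap M)'\cap M=B$. So $E_By$ lies in the closed convex hull of the conjugates of $y$ by unitaries of $B'\cap M$. Hence
$$
\|y-E_By\|_2\le\sup_{z\in U(B'\cap M)}\|[y,z]\|_2. \tag{2}
$$

**Lemma 3.2.** Let $C$ be a matrix subfactor of a II₁ factor $M$, and let $F\subseteq(C)_1^m$ be finite and nonempty. There is $p$ in $M$ with $\psi_m(\cdot\,;p)=\operatorname{dist}(\cdot,F)$.

*Proof.* Write $F=\{a^j:j\in\mathbb Z/n\}$ with $n\ge2$, allowing repetitions. Write $a^j_i=\frac12(v^j_i+v^j_{m+i})$ with unitaries of $C$. Put $D=\mathbb M_2\otimes C$. Since $C'\cap M$ is a II₁ factor, we can embed
$$
\mathbb M_n\otimes\mathbb M_n\otimes D^{\otimes\mathbb Z/n}
$$
in $M$ so that the copy of $C$ in the $0$th factor $D$ is the given one. Let $B$ be the first factor $\mathbb M_n$, let $X,Z\in B$ be its shift and clock matrices, and let $G=\{Z^j:j\in\mathbb Z/n\}$.

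*Condition (i).* Choose $u$ in $B$ by (F1). Since $L^2(M)=L^2(B)\otimes L^2(B'\cap M)$, we have
$$
\|z-E_{B'\cap M}z\|_2\le\kappa\sum_i\|[u_i,z]\|_2\qquad(z\in M).
$$
Thus $\beta$ vanishes on $(B)_1$. The other half of (i) follows from (2).

*Condition (ii).* Let $S$ be the flip of $\mathbb M_n\otimes\mathbb M_n$. The pair $(X\otimes1,Z\otimes Z)$ satisfies the same Weyl relations as $(X,Z)$, so it defines an embedding of $\mathbb M_n$. Hence there is a unitary $W$ with
$$
W(X^kZ^l\otimes1)W^*=X^kZ^l\otimes Z^l.
$$
The $X^kZ^l$ form an orthonormal basis of $B$. For a unitary $v=\sum v_{kl}X^kZ^l$ we get
$$
\|WvW^*-v\otimes v\|_2^2=2-2\sum_{k,l}|v_{kl}|^2\operatorname{Re}v_{0l}=\sum_{k,l}|v_{kl}|^2\,\|v-Z^l\|_2^2.
$$
Since $\sum|v_{kl}|^2=1$, this proves (ii).

*Choice of $q$.* Let $t\in D^{\otimes\mathbb Z/n}$ be the cyclic permutation unitary such that $\operatorname{Ad}t^j$ moves factor $j$ to position $0$. Both $Z$ and $Zt$ have $n$th power $1$, and their $j$th powers have trace zero for $0<j<n$. So there is a unitary $V$ with $VZV^*=Zt$. Put
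$$
A_i=\bigotimes_j\,(e_{11}\otimes v^j_i+e_{22}\otimes1),
$$
and let $b=e_{12}\otimes1$ in the $0$th factor.

Take $y=Z^j$ and $A=A_i$ in (1). Then $w=t^jA_it^{-j}$, so $c=e_{12}\otimes v^j_i$ in the $0$th factor, and $Q=v^j_i$. Thus $P(Z^j;q)=a^j$, and Lemma 3.1 applies. $\square$

We must also control arbitrary parameters. Following the axioms for distance predicates in [BBHU, §9], put
$$
\operatorname{err}_m(p)=\sup_x\inf_{x'}\max\big(\psi_m(x';p),\ d(x,x')-\psi_m(x;p)\big).
$$
For nonempty $F\subseteq(R)_1^m$ put
$$
\Delta(p,F)=\sup_x|\psi_m(x;p)-\operatorname{dist}(x,F)|.
$$

**Lemma 3.3.** The following hold in $R$ for every $\varepsilon>0$.

(a) For every nonempty finite $F$ there is $p$ with $\operatorname{err}_m(p)=0$ and $\Delta(p,F)\le\varepsilon$.

(b) For every $p$ there is a nonempty finite $F$ with $\Delta(p,F)\le3\operatorname{err}_m(p)+\varepsilon$.

*Proof.* For (a), apply Lemma 3.2 to $E_C(F)$, where $C=\mathbb M_{2^n}$ and $n$ is large.

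For (b), fix $\eta>0$. Choose a matrix subfactor $B$ with $4\kappa\sum_i\|u_i-E_Bu_i\|_2\le\eta/8$. By (2),
$$
\zeta(y)\ge\beta(y)\ge\|y-E_By\|_2-\eta/8.
$$
Therefore $\psi_m(x;p)\ge\operatorname{dist}(x,K)-\eta$, where $K=P((B)_1;q)$ is compact.

Put $r=\operatorname{err}_m(p)+\eta$ and $Y=\{x\in(R)_1^m:\psi_m(x;p)<r\}$. By the definition of $\operatorname{err}_m$, the set $Y$ is nonempty and
$$
\operatorname{dist}(x,Y)\le\psi_m(x;p)+r\quad\text{for all }x.
$$
Since $K$ is compact, $Y$ is covered by finitely many balls of radius $r+2\eta$. Choose a point of $Y$ in each ball that meets $Y$, and let $F$ be the resulting set. Then
$$
\operatorname{dist}(x,F)\le\psi_m(x;p)+3r+4\eta.
$$
Also $\psi_m(x;p)\le\operatorname{dist}(x,F)+r$, because $F\subseteq Y$ and $\psi_m$ is 1-Lipschitz. Take $\eta=\varepsilon/7$. $\square$

## 4. Quantifying over finite sets

Extend the basic formulas by *set variables* $X$. Each has an arity $m$ and ranges over the nonempty finite subsets of $(R)_1^m$. Allow the atomic formulas $\operatorname{dist}(x,X)$, with $x$ a tuple of variables, and the quantifiers $\inf_X$ and $\sup_X$. Call the resulting expressions *set formulas*. They have computable Lipschitz constants in all variables, where sets carry the Hausdorff distance.

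**Proposition 4.1.** From a set formula $\Phi(x;X_1,\dots,X_r)$ one can compute a basic formula $\Phi^*(x;p_1,\dots,p_r)$ and an integer $L\ge1$ such that, in $R$,
$$
|\Phi^*(x;p_1,\dots,p_r)-\Phi(x;F_1,\dots,F_r)|\le L\sum_i\Delta(p_i,F_i) \tag{3}
$$
for all arguments. In particular, a set formula without free set variables is equal on $R$ to a basic formula.

*Proof.* Use induction on $\Phi$. Translate $\operatorname{dist}(x,X)$ as $\psi_m(x;p)$. Connectives and ordinary quantifiers preserve (3), after adjusting $L$.

Suppose that $\Phi=\inf_X\Psi$ and that $\Psi^*$ satisfies (3) with constant $L$. Put
$$
\Phi^*=\inf_p\big(\Psi^*+3L\operatorname{err}_m(p)\big).
$$
Lemma 3.3(a) gives $\Phi^*\le\Phi+L\sum_i\Delta(p_i,F_i)$. Lemma 3.3(b) gives $\Phi^*\ge\Phi-L\sum_i\Delta(p_i,F_i)$. Finally, $\sup_X\Psi=-\inf_X(-\Psi)$. $\square$

### Restricted quantifiers

Let $\Phi$ be $L$-Lipschitz on a metric space with nonempty subsets $\mathcal X_0\subseteq\mathcal X_1$. Suppose a *penalty* $\omega$ vanishes on $\mathcal X_0$ and satisfies $\omega\ge\operatorname{dist}(\cdot,\mathcal X_1)$. Then
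$$
\inf_{\mathcal X_1}\Phi\ \le\ \inf(\Phi+L\omega)\ \le\ \inf_{\mathcal X_0}\Phi. \tag{4}
$$
It follows that set formulas are effectively closed under the four kinds of quantification below. In the first three, $\mathcal X_0=\mathcal X_1$.

**(Q1) Over $x\in X$.** Use $\omega=\operatorname{dist}(x,X)$.

**(Q2) Over nonempty $H\subseteq I_1\times\dots\times I_r$.** Use $\omega=\sup_{z\in H}\max_i\operatorname{dist}(z_i,I_i)$. Moving each point of $H$ to a nearest point of the product moves $H$ by at most $\omega$.

**(Q3) Over finite $H\subseteq I\times(R)_1$ with first projection equal to $I$.** Let $\omega$ be the Hausdorff distance between $I$ and the first projection of $H$. This is a set formula by (Q1). The set
$$
\{(i,z): i\in I\text{ and }d(i,a)\le\omega\text{ for some }(a,z)\in H\}
$$
has the required form and is within $\omega$ of $H$.

A *counter* is a nonempty finite subset of $(R)_1$ whose distinct points are at distance at least $\frac12$.

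**(Q4) Over counters $I$, provided that the value of $\Phi$ at a counter depends only on its cardinality.** Let $\mathcal X_1$ be the counters and $\mathcal X_0$ the 1-separated sets. Use
$$
\omega(I)=\sup_{x,y\in I}\min\big(d(x,y),1-d(x,y)\big).
$$
Let $J$ be a maximal $\frac12$-separated subset of $I$. Each $x\in I$ has $d(x,y)<\frac12$ for some $y\in J$, and then $d(x,y)\le\omega(I)$. So (4) applies. Its outer terms agree, because orthonormal families of unitaries give 1-separated sets of every finite cardinality.

### Arithmetic

A set formula *expresses* a property of counters, their elements and relations on them if it has value $0$ when the property holds and $1$ when it fails.

Equality within a counter is expressed by $\min(1,2d(x,y))$. Membership in a relation $H$ on counters is expressed by $\min(1,2\operatorname{dist}(x,H))$. Boolean operations are given by $1-\Phi$, $\max$ and $\min$. By (Q1) and (Q2), every second-order property of a finite list of counters, regarded as separate sorts, is expressible. The case of an empty relation is handled by a separate disjunct.

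In particular, $|I|=|J|$, $|I|+|J|=|K|$ and $|I|\cdot|J|=|K|$ are expressible, since each asserts the existence of a bijection. By (Q4), we can also quantify over positive integers. Induction on arithmetical formulas now gives:

**Lemma 4.2.** From a formula $\rho(n_1,\dots,n_r)$ of first-order arithmetic on the positive integers, one can compute a set formula expressing $\rho(|I_1|,\dots,|I_r|)$ for counters $I_1,\dots,I_r$. $\square$

**Proof of Theorem B.** Lemma 4.2 and Proposition 4.1 give the translation. Conversely, (F0) shows that $\mathrm{Th}(R)$ is computable from $\emptyset^{(\omega)}$, which has the degree of true arithmetic. $\square$

**Proof of Theorem A(1).** We first show that there is no $l$ for which every formula is, on $R$, a uniform limit of $\mathcal L_l$-formulas. Suppose there is. We may assume $l\ge3$.

Let $\Phi(I)$ express $|I|\in\emptyset^{(l+1)}$, and take $\Phi^*$ and $L$ from Proposition 4.1. Choose a basic $\varphi\in\mathcal L_l$ with $|\varphi-\Phi^*|<\frac18$ on $R$.

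Given $n\ge1$, search for a tuple $p$ from $\Omega$ and an $n$-element counter $I\subseteq\Omega$ with $\Delta(p,I)<1/(8L)$. They exist by Lemma 3.2 and density. The quantity $\Delta(p,I)$ is a basic $\mathcal L_3$-formula in $p$ and the elements of $I$. So by (F0) the search can be done with oracle $\emptyset^{(3)}$.

For the pair found, $|\varphi(p)-\Phi(I)|<\frac14$. By (F0) again, $\emptyset^{(l)}$ decides whether $n\in\emptyset^{(l+1)}$. This is impossible.

Now expand the language by predicates for the basic $\mathcal L_k$-formulas, and add their definitions to $\mathrm{Th}(R)$. Embeddings between models of the expanded theory are exactly the $k$-elementary embeddings. Existential formulas of the expanded language are $\mathcal L_{k+1}$-formulas.

If every $k$-elementary embedding between models of $\mathrm{Th}(R)$ were $(k+1)$-elementary, (F4) would contradict what we just proved. So some $k$-elementary inclusion $M\subseteq N$ of models changes the value of an $\mathcal L_{k+1}$-formula at a tuple $a$. Take a separable $M_0\preceq M$ containing $a$, and then a separable $N_0\preceq N$ containing $M_0$. $\square$

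**Proof of Theorem A(2).** We may assume $k\ge2$. Then every $M\equiv_kR$ is a II₁ factor, since II₁ factors are $\forall\exists$-axiomatizable [FHS].

Let $\mathcal S$ be the set of basic sentences that are positive in every $M\equiv_kR$. By compactness, $\theta\in\mathcal S$ if and only if there is a basic sentence $\chi\in\mathcal L_k$ such that $\chi^R<0$ and $\max(\theta,\chi)$ is positive in every tracial von Neumann algebra. By (F0) and (F3), $\mathcal S$ is arithmetical.

Choose an arithmetical $Y\in2^{\mathbb N}$ that is 1-generic relative to $\mathcal S$. This means that, for each set $U$ of binary strings recursively enumerable in $\mathcal S$, some initial segment of $Y$ either lies in $U$ or has no extension in $U$. The usual finite extension construction produces such a $Y$ computably from the jump of $\mathcal S$.

By Theorem B, there is a computable sequence of basic sentences $\sigma_n$ with $\sigma_n^R=Y(n)$. Let $U$ be the set of nonempty strings $s$ such that
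$$
\max_{n<|s|}|\sigma_n-s(n)|\in\mathcal S.
$$
No initial segment of $Y$ is in $U$, as $R$ itself shows. So some initial segment $s_0$ has no extension in $U$.

By compactness, for every $Y'\in2^{\mathbb N}$ extending $s_0$ there is a separable $M\equiv_kR$ with $\sigma_n^M=Y'(n)$ for all $n$. Distinct $Y'$ give distinct theories. $\square$

## 5. The definable predicates of $R$

To recognize a matrix tuple from finitely many approximate moments, we need stability that is uniform in the dimension. Results of this kind are due to Alekseev and Thom [AT1]; see also [DT]. We prove the form we need, using the dilation method of [GoH, DOT].

**Lemma 5.1.** For every $\varepsilon>0$ there is $\delta>0$ such that the following holds for all $n$. Let $f:U(n)\to(R)_1$ be Borel with finite range, and suppose
$$
|\tau(f(g)f(g')f(gg')^*)-1|\le\delta,\qquad|\tau(f(g))-\operatorname{tr}g|\le\delta
$$
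for all $g,g'$. Then there is an embedding $\pi:\mathbb M_n\to R$ with $\|f(g)-\pi(g)\|_2\le\varepsilon$ for all $g$.

*Proof.* Write $o(1)$ for quantities tending to $0$ with $\delta$, uniformly in $n$, $f$ and $g$.

*Dilation.* The first hypothesis gives $\|f(g)\|_2\ge1-\delta$ and $\|f(g)-f(gg')f(g')^*\|_2^2\le2\delta$. Define a contraction
$$
V:L^2(R)\to L^2(U(n))\otimes L^2(R),\qquad(V\xi)(g)=f(g)^*\xi.
$$
It commutes with the right action of $R$. If $\lambda$ is the left regular representation, then
$$
\phi(g):=V^*\lambda_gV=\int f(gg')f(g')^*\,dg'.
$$
Thus $\|\phi(g)-f(g)\|_2=o(1)$ and $\tau(\phi(g))=\operatorname{tr}g+o(1)$.

*Concentration on the standard representation.* Let $\Pi_\ell$ be the isotypic projection of $\lambda$ for the highest weight $\ell=(\ell_1\ge\dots\ge\ell_n)$. Put $w_\ell=\tau(V^*\Pi_\ell V)$, so that $\sum w_\ell\le1$. The Casimir eigenvalue is
$$
c(\ell)=\sum_i\ell_i^2+\sum_{i<j}(\ell_i-\ell_j).
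$$
The heat kernel at time $1/n$ is a probability measure that acts on representation $\ell$ by the scalar $e^{-c(\ell)/n}$. Convolve it with $\bar z$ times the Haar probability measure on the centre $\{z1:|z|=1\}$. The resulting measure $\mu$ has total variation at most $1$. It acts by $e^{-c(\ell)/n}$ if $\sum\ell_i=1$, and by $0$ otherwise.

The standard weight $\mathrm{st}=(1,0,\dots,0)$ has $c=n$. Every other weight with sum $1$ has $\ell_1\ge1$ and $\ell_n\le-1$, so
$$
c(\ell)\ge2+(n-1)(\ell_1-\ell_n)\ge2n.
$$
Integrating $\tau(\phi(g))=\operatorname{tr}g+o(1)$ against $\mu$ gives
$$
e^{-1}-o(1)\le w_{\mathrm{st}}e^{-1}+(1-w_{\mathrm{st}})e^{-2}.
$$
Hence $w_{\mathrm{st}}=1-o(1)$. Put $V_0=\Pi_{\mathrm{st}}V$ and $\phi_0(g)=V_0^*\lambda_gV_0$. Then $\|V-V_0\|_2=o(1)$, so $\|\phi_0(g)-f(g)\|_2=o(1)$.

*Correction.* View $V_0$ as a column of length $n^2$ over $R$. Give $\mathbb M_{n^2}(R)$ the trace $\operatorname{Tr}$ with $\operatorname{Tr}1=n^2$. On the range of $\Pi_{\mathrm{st}}$, the representation $\lambda$ extends to a unital $*$-homomorphism $\lambda:\mathbb M_n\to\mathbb M_{n^2}(R)$. Its relative commutant is a II₁ factor and contains
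$$
T=\int\lambda_gV_0V_0^*\lambda_g^*\,dg.
$$
We have $0\le T\le1$, $\operatorname{Tr}T\le1$, and $\operatorname{Tr}T^2=\int\|\phi_0(g)\|_2^2\,dg=1-o(1)$.

In this relative commutant choose a projection $E$ commuting with $T$, with $\operatorname{Tr}E=1$, such that $T\ge s$ on $E$ and $T\le s$ on $1-E$ for some $s\ge0$. Then
$$
\operatorname{Tr}((1-E)T^2)\le s\operatorname{Tr}((1-E)T)\le s\operatorname{Tr}(E(1-T))\le\operatorname{Tr}(ET(1-T)).
$$
Therefore $\tau(V_0^*EV_0)=\operatorname{Tr}(ET)\ge\operatorname{Tr}T^2=1-o(1)$.

Since $\operatorname{Tr}E=1$, we can extend the polar decomposition to $EV_0=U|EV_0|$, where $U$ is a column with $U^*U=1$ and $UU^*=E$. Then
$$
\|V_0-U\|_2^2\le2-2\tau(|EV_0|)\le2-2\tau(V_0^*EV_0)=o(1).
$$
The map $\pi(a)=U^*\lambda(a)U$ is the required embedding. $\square$

For $A\subseteq\Omega^m$ write $[A]=\{vav^*:a\in A,\ v\in U(R)\}$.

**Proposition 5.2.** If $A\subseteq\Omega^m$ is nonempty and arithmetical, then $\operatorname{dist}(\cdot,[A])$ is a definable predicate.

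*Proof.* Fix $\varepsilon>0$, and let $\delta>0$ be a small rational. Put
$$
t(x,y,z)=(\tau(x),\tau(xy^*),\tau(xyz^*))\in[-1,1]^6,
$$
using real and imaginary parts and the supremum norm. Fix a finite $\delta$-dense set $\Lambda$ of rational points in this cube.

Given $a\in\Omega^m$, compute a power $n$ of $2$ with $a\in\mathbb M_n^m$. Compute also a list $b_1,\dots,b_{N(a)}$ in $\Omega\cap\mathbb M_n$ that begins with $a$ and is $\delta$-dense in $(\mathbb M_n)_1$. Finally compute *colours* $c_a(i,j,l)\in\Lambda$ within $\delta$ of $t(b_i,b_j,b_l)$. For $z\in(R)_1^{N(a)}$ put
$$
D_a(z)=\max_{i,j,l}\|t(z_i,z_j,z_l)-c_a(i,j,l)\|.
$$
Every unitary conjugate of the list $b$ has $D_a\le\delta$.

Conversely, suppose $D_a(z)\le2\delta$. For $g\in U(n)$ let $f(g)=z_i$, where $i$ is least with $\|b_i-g\|_2\le\delta$. Then $f$ satisfies the hypotheses of Lemma 5.1 with $O(\delta)$ in place of $\delta$. If $b_i=\frac12(g+g')$ with $g,g'$ unitary, expansion into inner products gives
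$$
\big\|z_i-\tfrac12(f(g)+f(g'))\big\|_2^2=O(\delta).
$$
The implied constants are absolute. So if $\delta$ is small enough in terms of $\varepsilon$, then $(z_1,\dots,z_m)$ is within $\varepsilon$ of $\pi(a)$ for some embedding $\pi:\mathbb M_n\to R$. The tuple $\pi(a)$ is a unitary conjugate of $a$.

Define
$$
\Phi(x)=\inf_{a\in A}\ \inf_z\Big(d\big(x,(z_1,\dots,z_m)\big)+\tfrac2\delta\max(0,D_a(z)-\delta)\Big). \tag{5}
$$
All distances are at most $2$, so
$$
\operatorname{dist}(x,[A])-\varepsilon\le\Phi(x)\le\operatorname{dist}(x,[A]).
$$
By Proposition 4.1, it remains to write $\Phi$ as a set formula.

Use counters $I,J$ and a relation $\preceq$ on $I$. Call them *valid* if $|J|$ is the code number of some $a\in A$, $|I|=N(a)$, and $\preceq$ is a reflexive linear order. Validity is expressible by Lemma 4.2.

The rank of $i\in I$ is the cardinality of the counter $\{j:j\preceq i\}$. So there are set formulas $\chi_c(i,j,l)$, for $c\in\Lambda$, expressing that the ranks of $i,j,l$ have colour $c$. There are also set formulas $\nu_s(i)$, for $s\le m$, expressing that $i$ has rank $s$.

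For $H$ as in (Q3), replace $D_a(z)$ and the distance term in (5) by, respectively,
$$
\max_{c\in\Lambda}\ \sup_{(i,y),(j,y'),(l,y'')\in H}\big(\|t(y,y',y'')-c\|-2\chi_c(i,j,l)\big)
$$
and
$$
\max_{s\le m}\ \sup_{(i,y)\in H}\big(\|x_s-y\|_2-2\nu_s(i)\big).
$$
These equal the original terms when $H$ is the graph of a function $z$. They do not increase when $H$ is shrunk to such a graph. So for valid data, the infimum over $H$ is the inner infimum in (5).

Truncate this value at $2$, and assign the value $2$ to invalid data. Take the infimum over $\preceq$ by (Q2). The result depends only on $x$, $|I|$ and $|J|$. By (Q4) we may take the infimum over $I$ and $J$, which gives $\Phi$. $\square$

**Proof of Theorem C.** Basic formulas are Lipschitz and invariant, and they are arithmetical by (F0).

Conversely, let $f$ be $L$-Lipschitz, invariant and arithmetical. For rational $r$ put $A_r=\{a\in\Omega^m:f(a)<r\}$. If $A_r\neq\emptyset$, then $f(x)\le r+L\operatorname{dist}(x,[A_r])$. Moreover, this distance is $0$ whenever $f(x)<r$. Since $f$ is bounded, it is uniformly approximated by functions
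$$
\min_r\big(r+L\operatorname{dist}(x,[A_r])\big),
$$
where $r$ ranges over a finite set of rationals with $A_r\ne\emptyset$. Apply Proposition 5.2. $\square$

## 6. Existentially closed models of $\mathrm{Th}(R)$

We prove Theorem D. Below, $\mathcal U$ is a nonprincipal ultrafilter on $\mathbb N$.

**Step 1: an arithmetical sequence witnessing the failure of model completeness.** By Theorem A(1) with $k=0$, there are models $N_0\subseteq N_1$ of $\mathrm{Th}(R)$ and a tuple $w\in(N_0)_1^m$ at which some universal formula changes value. After approximation and an affine change, we obtain a basic universal formula $\theta$ with
$$
\theta^{N_0}(w)<0,\qquad\theta^{N_1}(w)>2.
$$
Let $L\ge1$ be an integer Lipschitz constant for $\theta$.

Call a basic existential formula $\chi(x)$ a *certificate* if
$$
\sup_x\min\big(1-\chi(x),\ \theta(x)-2\big)\le0
$$
holds in $R$. Then $\chi(x)<1$ implies $\theta(x)\le2$ in every model of $\mathrm{Th}(R)$. In particular, $\chi^{N_0}(w)\ge\chi^{N_1}(w)\ge1$.

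By (F0), the certificates have an arithmetical enumeration $\chi_1,\chi_2,\dots$. Since $N_0\equiv R$, for each $n$ there is $w_n\in\Omega^m$ with
$$
\theta^R(w_n)<0,\qquad\chi_j^R(w_n)>\tfrac34\quad(j\le n).
$$
Choose the first such tuple. Then $n\mapsto w_n$ is arithmetical, again by (F0).

**Step 2: attaching this sequence to a given tuple.** Let $M$ be a separable e.c. model of $\mathrm{Th}(R)$. We may assume $M\preceq R^{\mathcal U}$. Fix $b\in(M)_1^l$ and $0<\eta<1/(2L)$. The set
$$
A=\{(a,w_n):n\ge1,\ a\in(\Omega\cap\mathbb M_{2^n})^l\}
$$
is arithmetical. For every $y\in(R)_1^l$ we have $\inf_x\operatorname{dist}((y,x),[A])=0$.

By Proposition 5.2, this distance is a definable predicate. By Łoś's theorem and elementarity, there is $c\in(M)_1^m$ such that the predicate is less than $\eta$ at $(b,c)$. Choose representing sequences $(b_\iota)$ and $(c_\iota)$ of contractions. For $\mathcal U$-almost all $\iota$ there are $n_\iota$, a tuple $a_\iota\in(\mathbb M_{2^{n_\iota}})_1^l$ and $v_\iota\in U(R)$ with
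$$
d\big((b_\iota,c_\iota),\ v_\iota(a_\iota,w_{n_\iota})v_\iota^*\big)<\eta. \tag{6}
$$
In particular, $\theta^M(c)\le L\eta<\frac12$.

**Step 3: bounding $n_\iota$.** Since $M$ is e.c., $\theta^N(c)<\frac12$ in every model $N\supseteq M$ of $\mathrm{Th}(R)$. Apply compactness to the diagram of $M$. We obtain a nonnegative basic quantifier-free formula $\varphi$, a tuple $c'$ from $M$ with $\varphi(c,c')=0$, and a rational $\alpha>0$, such that in $R$
$$
\varphi(x,y)<\alpha\ \Longrightarrow\ \theta(x)\le1.
$$
The formula
$$
\chi(x)=\inf_{x',y}\big(\alpha^{-1}\varphi(x',y)+L\,d(x,x')\big)
$$
is therefore a certificate, say $\chi=\chi_j$. It is $L$-Lipschitz, and $\chi^M(c)=0$.

If $n_\iota\ge j$, then (6) gives $\chi^R(c_\iota)>\frac34-L\eta>\frac14$. Hence $n_\iota<j$ for almost all $\iota$. So $b$ is within $\eta$ of a tuple in a copy of $\mathbb M_{2^j}$ inside $R^{\mathcal U}$.

That copy is unitarily conjugate to a copy inside $M$. Since $M\preceq R^{\mathcal U}$ and the unitary group is definable, $b$ is within $2\eta$ of a tuple in a matrix subfactor of $M$. As $b$ and $\eta$ were arbitrary, $M$ is hyperfinite. By Murray and von Neumann's uniqueness theorem, $M\cong R$.

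**Consequences.** Let $N$ be an e.c. embeddable factor containing $L(\mathbb F_2)$. A separable elementary substructure containing $L(\mathbb F_2)$ is e.c. and not hyperfinite. Hence $N\not\equiv R$, although $R$ is also an e.c. embeddable factor.

The infinitely generic embeddable factors are e.c., every embeddable factor is contained in one, and inclusions between them are elementary [FGHS, Propositions 5.7, 5.10, 5.11]. Choose an infinitely generic $N$ with $R\subseteq L(\mathbb F_2)\subseteq N$. Since $N\not\equiv R$, the factor $R$ is not infinitely generic. $\square$

## 7. Continuum many theories of e.c. factors

In this section "e.c." refers to the class of all tracial von Neumann algebras. Such algebras are II₁ factors [GHS]. We use two more standard results.

**(F5) HNN extensions** [U]. Any two embeddings of one tracial von Neumann algebra into another become unitarily conjugate in some tracial extension.

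**(F6) Effective perfect set theorem** (Harrison; see [Mo, 4F.1]). A lightface $\Sigma^1_1$ subset of $2^{\mathbb N}$ with a non-hyperarithmetical member contains a perfect set.

Let $M$ be e.c., let $u$ be an $h$-tuple of contractions in $M$, and put $B=W^*(u)$. Then
$$
\beta(y;u)\ge\|y-E_By\|_2\qquad(y\in(M)_1). \tag{7}
$$
This is the bicommutant argument of [G]. In $M*_B(B\bar\otimes L\mathbb Z)$, the generator $z$ of $L\mathbb Z$ commutes with $u$ and satisfies $\|[y,z]\|_2=\sqrt2\,\|y-E_By\|_2$. The universal formula $\beta$ has the same value there as in $M$.

**Lemma 7.1.** Let $C$ be a tracial von Neumann algebra and $F\subseteq(C)_1^m$ a nonempty countable set. There are an extension $N\supseteq C$ and $p$ in $N$ such that $\psi_m(\cdot\,;p)=\operatorname{dist}(\cdot,F)$ in every e.c. extension of $N$.

*Proof.* We follow Lemma 3.2, with $\Gamma=SL_3(\mathbb Z)$ in place of $\mathbb Z/n$. Write $F=\{a^g:g\in\Gamma\}$ and $a_i^g=\frac12(v_i^g+v_{m+i}^g)$ with unitaries of $C$. Put $D=\mathbb M_2\otimes C$. Place $C$ and $b=e_{12}\otimes1$ in the factor of $D^{\bar\otimes\Gamma}$ indexed by the identity.

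Let $\sigma_g$ be the shift that moves factor $g'$ to position $g'g^{-1}$. For $i\le 2m$ let
$$
\alpha_i=\bigotimes_g\operatorname{Ad}(e_{11}\otimes v_i^g+e_{22}\otimes1).
$$
These automorphisms define a trace-preserving action of $\Gamma*\mathbb F_{2m}$. In the crossed product they are implemented by unitaries $t_g$ and $A_i$.

Tensor the crossed product with $L\Gamma\bar\otimes L\Gamma$, and let $B$ be the first copy of $L\Gamma$. Each of the assignments
$$
\lambda_g\mapsto1\otimes\lambda_g,\qquad\lambda_g\mapsto\lambda_g\otimes\lambda_g,\qquad\lambda_g\mapsto\lambda_gt_g
$$
extends to a trace-preserving embedding of $B$. By (F5), they are implemented by unitaries $S$, $W$ and $V$ in some extension $N$. Put $u_i=\lambda_{g_i}$ and $G=\{\lambda_g:g\in\Gamma\}$.

In any e.c. extension of $N$, condition (i) of Lemma 3.1 follows from (7) and from (F2), applied to the conjugation action on $L^2$. For a unitary $v=\sum v_g\lambda_g$ in $B$,
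$$
\|WvW^*-v\otimes v\|_2^2=2-2\sum_g|v_g|^2\operatorname{Re}v_g=\sum_g|v_g|^2\,\|v-\lambda_g\|_2^2.
$$
This gives (ii).

Finally, take $y=\lambda_g$ and $A=A_i$ in (1). Then $c=\sigma_g\alpha_i\sigma_g^{-1}(b)=e_{12}\otimes v_i^g$ in the identity factor. So $P(\lambda_g;q)=a^g$, and Lemma 3.1 applies. $\square$

**Proof of Theorem E.** By iterating Lemma 7.1 and taking e.c. extensions, build a chain $(M_\alpha)_{\alpha<\omega_1}$ of e.c. algebras with the following property. For every $m$, each nonempty countable subset of $(M_\alpha)_1^m$ has a parameter as in Lemma 7.1 in $M_{\alpha+1}$.

The union $M$ is e.c., and each countable subset of $M$ lies in some $M_\alpha$. Thus Lemma 3.3(a) holds in $M$ with "countable" in place of "finite".

So does Lemma 3.3(b). In its proof take $B=W^*(u)$ and use (7). The set $K$ is now separable, so countably many balls cover $Y$.

Consequently Proposition 4.1 holds in $M$, with set variables ranging over nonempty countable sets. The arguments for (Q1), (Q2) and (Q4) also apply. The Hausdorff distance is now a pseudometric, almost nearest points replace nearest points, and counters may be countably infinite. We can therefore express full second-order logic on countable sets.

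A sentence $\rho$ of second-order arithmetic is true exactly when some countable set carries a structure satisfying the second-order Peano axioms and $\rho$. Hence $\mathrm{Th}(M)$ computes true second-order arithmetic. In particular, it is not hyperarithmetical.

Let $\mathcal T\subseteq2^{\mathbb N}$ be the set of theories of separable e.c. factors. It contains $\mathrm{Th}(M)$, since elementary substructures of $M$ are e.c. We claim that $\mathcal T$ is $\Sigma^1_1$.

Code a separable algebra by the moments of a sequence dense in its unit ball. The values of all basic formulas on this sequence are the unique solution of Tarski's recursive conditions, which are arithmetical in the code and the values. So "this is a code of a tracial von Neumann algebra with theory $T$" is $\Sigma^1_1$.

The coded algebra is e.c. exactly when the following holds. For each basic existential formula $\varphi$, each tuple $a$ from the sequence and each rational $r<\varphi(a)$, the condition $\varphi(a)\le r$ is inconsistent with the diagram and the axioms of tracial von Neumann algebras. By compactness and (F3), this condition is arithmetical in the code.

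Quantifying existentially over codes proves the claim. By (F6), $|\mathcal T|=2^{\aleph_0}$. $\square$
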